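# Branched surfaces without sinks: a complete criterion for carrying a lamination

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact branched surface in a 3-manifold fully carries a lamination if and only if it has a splitting with no sink sectors. Nothing is assumed about the manifold, the complementary regions, or the surfaces carried. This extends Li's theorem on laminar branched surfaces and answers a question of Gabai and Oertel. It follows that fully carrying a lamination is decidable, which Agol and Li had proved for branched surfaces carrying no spheres or tori.

## 1. Introduction

Throughout, $B$ is a compact branched surface without boundary, with generic branch locus $L$, in an arbitrary 3-manifold $M$. Its fibred neighbourhood is $N(B)$. A *sector* is a component of $B-L$. The *branch direction* points from the two-sheeted side of $L$ to the one-sheeted side.

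A *sink* is a sector, of any topological type, that has nonempty boundary and into which the branch direction points along its whole boundary. A *splitting* of $B$ is a branched surface obtained by cutting $N(B)$ open along a compact surface transverse to the fibres.

### Previous results

Gabai and Oertel asked when a branched surface fully carries a lamination ([GO, Problem 3.4], [G2, Problem 2.1]). The best answers known to us are the following.

* Li [Li, Theorem 1] takes $M$ closed and orientable. He calls $B$ *laminar* if its horizontal boundary is incompressible and has no sphere component, $M-B$ is irreducible, there is no monogon or Reeb component, and there is no sink disc after trivial bubbles are collapsed. He proves that (a) a laminar branched surface fully carries an essential lamination, and (b) every essential lamination, except a lamination by planes, is fully carried by a laminar branched surface.
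* Agol and Li [AL, Theorems 2.8 and 3.6] deduce an algorithm that decides whether $B$ fully carries a lamination, provided that $M$ is orientable and **$B$ carries no sphere and no torus**.
* For coorientable $B$ there are two further sufficient conditions. Zannad [Za] assumes that $B$ has no twisted curve. Lyu [Ly] assumes that $B$ has no sink disc, carries no torus, and has no disc or sphere component in its horizontal boundary.
* For abstract branched surfaces, not required to lie in a 3-manifold, Mosher showed that the question is undecidable (see [G2]).

### New results

We answer the question for all compact branched surfaces in 3-manifolds.

**Theorem A.** *$B$ fully carries a lamination if and only if some splitting of $B$ has no sinks.*

**Theorem B.** *There is an algorithm that decides whether a compact branched surface, properly embedded in a 3-manifold, fully carries a lamination.*

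We also extend each half of Li's theorem beyond the essential setting.

**Theorem C.** *Suppose that every sink of $B$ contains a two-sided simple closed curve $c$ such that no embedded disc in $N(B)$, transverse to the fibres, has boundary covering $c$. Then $B$ fully carries a lamination. In particular, every branched surface without sinks does.*

**Theorem D.** *Let $\lambda$ be a lamination fully carried by $B$, with no sublamination by planes. After finitely many leaves are replaced by laminated $I$-bundles, possibly with holonomy, $\lambda$ is fully carried by a splitting of $B$ without sinks.*

Laminar branched surfaces, with trivial bubbles collapsed, satisfy the hypothesis of Theorem C by [Li, Lemma 2.4]. So Theorem C contains the existence statement in (a), while allowing compressions, monogons, bubbles, spheres and Reeb components. Theorem D is the counterpart of (b) for arbitrary laminations, and it removes sinks of every topological type. Theorem A has no exception for planes because a closing lemma (Proposition 7) lets us change the lamination. We give no explicit bound on the running time in Theorem B.

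Several ideas are borrowed. Pushing holonomy along the branch direction comes from [Li, §4], and absorbing it by self-similar thickening comes from [G1]. Seeking attracting holonomy in each minimal set follows [ET, KR]. Lemma 6 is a Kneser–Haken argument. The weights in Section 5 come from a Haar-measure construction, in the spirit of [Sa, Le]. We prove everything in the form needed.

## 2. Ordered surfaces

A *chart* of $B$ is an open set of one of the three standard forms. It is a union of smooth discs $S_1<\dots<S_k$ with $k\le3$, its *sheets*, listed in vertical order. Vertical orders always refer to a local coorientation and reverse with it. We write $+$ for the ordered sum of linearly ordered sets.

An *ordered surface* over an open set $V\subset B$ is a surface $X$ with a map $p\colon X\to V$ and linear orders on the fibres, of the following local form. Over a chart, $X$ is a disjoint union of products $S_i\times Y_i$, where the $Y_i$ are discrete ordered sets, and the fibre over $b$ is the sum of those $Y_i$ with $b\in S_i$. By default $V=B$.

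The components of $X$ are its *leaves*, and there may be any number of them. We call $X$ *full* if $p$ is onto, *countable* if its fibres are countable, and *coorientable* if every leaf is. A carried lamination, with its leaf topology, is an ordered surface. So is any union of leaves of an ordered surface.

Fix a fine triangulation of $B$, with $n$ triangles, in which $L$ is a subcomplex. Let $X_\sigma$ be the ordered set of lifts of a simplex $\sigma$. If $\tau$ is a face of $\sigma$, then $X_\sigma$ is naturally a convex subset of $X_\tau$. Conversely, a commuting system of such inclusions defines an ordered surface provided that:

$(*)$ For each vertex $v$, the set $X_v$ is a sum of sets $Y_i$, one for each sheet $S_i$ at $v$. For $\sigma\ni v$, the set $X_\sigma$ is the sum of those $Y_i$ with $\sigma\subset S_i$.

Lifts of triangles are *tiles*. Each tile has a *neighbour* across each of its edges. The *area* of a compact leaf is its number of tiles.

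We use two operations.

**Thickening.** Replace each leaf by a flat bundle over it with nonempty ordered fibre, and order lexicographically. Over a cooriented leaf, such a bundle is given by an order-preserving action of the fundamental group. *Doubling* replaces each leaf by its coorientation double cover, and makes $X$ coorientable.

**Completion.** For an ordered set $Y$, let $\hat Y$ be the inverse limit of its partitions into finitely many convex sets. This is a compact, totally disconnected ordered space, and $\widehat{Y+Y'}=\hat Y+\hat Y'$. The points of $Y$ are isolated and dense. Every other point is a limit from exactly one side.

Completing the fibres gives an ordered surface $\hat X\supset X$. Each new leaf is cooriented by the side from which it is a limit, so $\hat X$ is coorientable if $X$ is. We give the fibres of $\hat X$ their order topology. Holonomy germs and minimal sets then make sense as for laminations, and Reeb stability holds: a compact part of a leaf with trivial holonomy germs lifts to all nearby leaves. An *interval* is a nonempty clopen convex subset of a fibre.

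**Lemma 1.** *(a) A full ordered surface whose fibres are isomorphic to compact subsets of $\mathbb R$ is realized by a lamination fully carried by $B$.*

*(b) If there is any full ordered surface, then $B$ fully carries a lamination.*

*Proof.* (a) Embed each $X_v$ in the fibre of $N(B)$ over $v$, putting $Y_i$ in the part belonging to $S_i$. The increasing embeddings of a compact subset of $\mathbb R$ in a segment form a convex set, so these embeddings extend over edges and triangles.

(b) A *cut* divides an ordered set into nonempty lower and upper parts. Take the cuts between sheets in the sets $X_v$, together with any finite set of further cuts. Close this family under extension and restriction along the inclusions $X_\sigma\subset X_\tau$. The resulting family is countable. Form the completion using only these cuts. Its fibres are compact metrizable ordered spaces, so (a) applies. ∎

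## 3. Proof of Theorem C

### 3.1. An absorbing automorphism

Consider countable ordered sets equipped with an increasing automorphism. Let $E$ be $\mathbb Q$ with the identity, and let $P_\pm$ be $\mathbb Q$ with $x\mapsto x\pm1$. A countable dense order in which every orbit is unbounded in both directions is isomorphic to $P_+$ or $P_-$, as one sees by matching fundamental domains.

Call $E$, $E+P_++E$ and $E+P_-+E$ *beads*. Let $U$ be a sum of beads indexed by $\mathbb Q\cap[0,1]$, with first and last bead $E$, in which each of the three types is dense. By back-and-forth, $U$ is unique up to isomorphism. Write $u$ for its automorphism.

**Lemma 2.**

*(a) Let $Y$ be a countable ordered sum of copies of $E$, $P_\pm$ and $U$, with a first and a last summand. Suppose that $U$ occurs, and that each $P_\pm$ is immediately preceded and followed by a $U$. Then $Y\cong U$.*

*(b) $U$ is isomorphic to its order reversal $U^{op}$. The map $u$ has both an increasing and a decreasing square root.*

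*(c) If $\Lambda$ is a connected surface other than a closed disc, then $\pi_1\Lambda$ has an order-preserving action on $U$ in which every boundary circle acts by a conjugate of $u$.*

*Proof.* (a) Write each summand $U$ as $E+U^\circ+E$, and consider the maximal convex pieces of the complement of all the $U^\circ$. A piece containing a $P_\pm$ is exactly $E+P_\pm+E$. Any other piece is a countable sum of copies of $E$, hence is $E$. The first and last pieces are $E$, and any two pieces are separated by a $U^\circ$. So $Y$ satisfies the definition of $U$.

(b) Reversal exchanges $P_+$ and $P_-$, so $U^{op}\cong U$. Translating by $\pm t$ in each $P_\pm$ defines a group $(u^t)_{t\in\mathbb Q}$, and $u^{1/2}$ is an increasing root. By (a), $U\cong U^{op}+U$. Map the first summand to the second by the identity, and the second to the first by $u$. This is a decreasing root.

(c) By uniqueness of $U$, every $u^t$ with $t\ne0$ is conjugate to $u$. In particular $aua^{-1}=u^2$ for some $a$, so $u=[a,u]$. This settles the case where $\Lambda$ is compact and orientable with one boundary circle.

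Otherwise the boundary circles are independent in $H_1(\Lambda;\mathbb Q)$, except that their sum vanishes when $\Lambda$ is compact and orientable. Hence some homomorphism $t\colon\pi_1\Lambda\to\mathbb Q$ is nonzero on all of them. Let $\gamma$ act by $u^{t(\gamma)}$. ∎

### 3.2. Moving punctures

Discard the components of $B$ that are closed surfaces, since they carry themselves. Over a neighbourhood of $L$ there is a full ordered surface with all fibres isomorphic to $\mathbb Q$: take $Y_i=\mathbb Q$ at the double points, and extend along $L$ using $\mathbb Q+\mathbb Q\cong\mathbb Q\cong\mathbb Q^{op}$.

Over a sector, an ordered surface is just a flat bundle. A once-punctured sector is built from a collar of its boundary by attaching 1-handles, and flat bundles extend over 1-handles. We obtain a countable full ordered surface $X$ over $B$ minus finitely many *punctures*.

Within a sector, punctures can be moved by a homeomorphism. They can also be merged: enclose them in a disc and extend the boundary bundle radially over the once-punctured disc.

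A puncture can also cross $L$ in the branch direction. Take a chart $S_1\cup S_2$ with the puncture $z$ in $S_1-S_2$. There $X$ is the sum of a flat bundle over $S_1-z$ and one over $S_2$. Move the first bundle by a compactly supported homeomorphism of $S_1$ taking $z$ to a point $z'\in S_1\cap S_2$, and restrict the second to $S_2-z'$.

In each sector that is not a sink, choose a boundary arc where the branch direction points out. Following these choices, every sector leads to a sink or to a cycle of sectors, and distinct cycles are disjoint. Each cycle gives a simple closed *forward curve*, which crosses $L$ at least once and only in the branch direction. Together with the given curves in the sinks, these form a disjoint family.

Move and merge the punctures so that there is one on each curve and no others. Then double $X$ and pass to $\hat X$.

### 3.3. Slitting and regluing

Fix one curve $c$, with puncture $z$, and direct it along the branch direction if it meets $L$. Let $F$ be the fibre of $\hat X$ at a point just before $z$. Each component of $p^{-1}(c-z)$ is an arc through exactly one point of $F$. The arcs covering all of $c-z$ form an interval $F_0\subset F$. The others begin over $L$, where their sheet joins $c$. Thus $F_0\ne F$ for a forward curve, and $F_0=F$ for a curve in a sink.

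Slit $\hat X$ open along all these arcs. Each has a left and a right lip, so the lips form a set $F^l\sqcup F^r$. Continuing a lip past $z$, on its own side of $c$, gives a homeomorphism
$$h\colon F^l\sqcup F^r\to F_0^l\sqcup F_0^r .$$
It preserves the two summands if $c$ is two-sided, and exchanges them otherwise. It is either increasing on both or decreasing on both.

We may reglue by any increasing bijection $\phi\colon F^l\to F^r$ that agrees with the old gluing $\phi_0$ outside $F_0$. Regard $\phi$ as an involution of $F^l\sqcup F^r$. The result is an ordered surface, and it extends over $z$ exactly when $\phi h=h\phi$.

Let $T$ be the clopen set of lips outside the image of $h$. Define the *core*
$$C^l\sqcup C^r=\bigcap_{k\ge0} h^k(F^l\sqcup F^r).$$
The sets $C^l$ and $C^r$ are nonempty, compact and convex, and $h$ is a homeomorphism of the core. The complement of the core is the disjoint union of the open sets $h^k(T)$. There we set
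$$\phi(h^kt)=h^k(\phi_0t)\qquad(t\in T).$$
This commutes with $h$ and respects coorientations of leaves. Since $F_0$ is convex, $h^k(T)$ surrounds the image of $h^{k+1}$ in the same way on the left as on the right. So $\phi$ is increasing, and $C^l$ and $C^r$ occupy corresponding positions.

Perform this partial regluing at every curve, and fill in the points over the punctures. We obtain a coorientable surface $X^*$ whose boundary consists of the core lips. It remains to match the cores.

### 3.4. Matching the cores

At each curve there are three cases.

1. $h$ preserves $C^l$ and $C^r$ and is increasing.
2. $h$ preserves them and is decreasing.
3. $h$ exchanges them.

In cases 1 and 3, call $C^l$ and $C^r$ *cells*. In case 2, coorientability shows that $h$ has no fixed point. It therefore exchanges the compact halves $\{x<hx\}$ and $\{x>hx\}$ of each of $C^l$ and $C^r$. These four halves are then the cells.

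The first return map $g$ of a cell, which is $h$ or $h^2$, is increasing. Its fixed points lie on boundary circles of $X^*$, and they include the ends of the cell. A *bump* is a nonempty set $(a,b)$ between consecutive fixed points. Each bump is open and so meets $X$. Hence there are countably many bumps.

Call a fixed point *flexible* if its leaf in $X^*$ is not a closed disc. If the leaf is a disc, apply Reeb stability to a slightly smaller disc in its interior. This shows that $g$ is the identity near the fixed point, in the whole fibre $F^l$ or $F^r$. It follows that **both ends of every bump are flexible**.

Moreover, **every cell has a flexible end**. For a forward curve, $T$ meets both $F^l$ and $F^r$. For $t\in T$, the sequence $g^kt$ is strictly monotone and converges to an end of a cell, which is therefore flexible. In case 2, applying $h$ reaches the other half. For a curve in a sink, every fixed point is flexible. Indeed, a disc leaf could be embedded in $N(B)$ as in Lemma 1(a), contrary to hypothesis.

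Now keep only the countably many leaves of $X^*$ that contain a point of $X$, an end of a cell, or an end of a bump. Thicken the disc leaves with fibre $\mathbb Q$, and all other leaves by the actions of Lemma 2(c). Then each bump becomes $P_\pm$, each retained flexible point becomes $U$, and every other retained fixed point becomes $E$. By Lemma 2(a), every cell becomes isomorphic to $U$.

We can now define $\phi$ on the thickened cores.

1. In case 1, take any increasing conjugacy $C^l\to C^r$.
2. In case 2, take an increasing conjugacy between the lower halves, and extend it by $\phi h=h\phi$.
3. In case 3, use Lemma 2(b) to choose $\psi\colon C^l\to C^l$ with $\psi^2=h^2$, increasing or decreasing according as $h$ is. Put $\phi=h\psi^{-1}$ on $C^l$. Then $\phi h=\psi=h\phi$ on $C^l$, so the involution $\phi$ commutes with $h$.

Regluing gives a full ordered surface over $B$, and Lemma 1(b) finishes the proof. ∎

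## 4. Drains and traps

A convex set $J$ of tiles over a triangle *crosses* an edge of that triangle if the neighbours of its tiles across that edge all lie over one triangle. These neighbours then form a convex set, the image of $J$. We write $J\to J'$ if $J$ crosses an edge and its image lies in $J'$. The arrow is *strict* if the image is not all of $J'$.

A *packet* is a finite, possibly empty, disjoint family of convex sets, each of which crosses all three of its edges onto members of the family.

A *drain* is a finite partition of the tiles into nonempty convex *blocks* with the following property. Some of the blocks form a packet, and every other block begins a chain of blocks $J_0\to\dots\to J_k$ containing a strict arrow.

**Lemma 3.** *If a lamination $\lambda$ fully carried by $B$ has a drain with closed blocks, then $\lambda$ is fully carried by a splitting of $B$ without sinks. If any full ordered surface has a drain, then $B$ has a splitting without sinks.*

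*Proof.* The gaps between consecutive points of $\lambda$ in the fibres of $N(B)$ form an $I$-bundle over a surface $\Sigma$. This is the splitting surface of [AL]. It is transverse to the fibres, its boundary is the core of the vertical boundary of $N(B)$, and it is triangulated by lifts of simplices of $B$.

Let $K\subset\Sigma$ be the finite subcomplex consisting of $\partial\Sigma$ and the triangles that separate consecutive blocks. Enlarge $K$ by small discs about its vertices and much thinner bands about its edges, and round the corners. This gives a compact surface $K^+$. Over each triangle, a straight segment heading to the barycentre crosses the frontier of $K^+$ only transversely and outward. A small perturbation preserves this property and puts the projection of the frontier in general position.

Split along $K^+$ to obtain $B'$. It fully carries $\lambda$. Its branch locus comes from the frontier of $K^+$, with the branch direction pointing out of $K^+$.

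Call a path in $B'$ *forward* if it crosses the branch locus only in the branch direction. The points of $B'$ over barycentres correspond to the blocks. By the choice of $K^+$, a forward path leads from every sector to one of these points.

Suppose that $J\to J'$ across an edge $e$. Follow $J$ from its barycentre to the midpoint of $e$, and on to the next barycentre. No gap inside $J$ meets $K^+$ on the way, because neither its edge over $e$ nor the two adjacent triangles lie in $K$. So the first half of the path stays in one sector, and the second half is forward. If the arrow is strict, the path crosses the branch locus.

The packet is cut off from the rest of $\lambda$ and is not cut inside its blocks, so it gives closed surface components of $B'$. Every other sector begins a forward path that crosses the branch locus, and so is not a sink.

For the second assertion, include the cuts between blocks in the proof of Lemma 1(b). The drain then passes to the resulting lamination, with closed blocks. ∎

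Now consider an ordered surface with compact, totally disconnected fibres. A *trap* is a cycle $J_0\to\dots\to J_{k-1}\to J_0$ of pairwise disjoint intervals of tiles, with at least one strict arrow.

**Lemma 4.** *Suppose that a packet of intervals and finitely many traps, all disjoint, together meet every leaf. Then there is a drain whose blocks are intervals.*

*Proof.* Let $W_0$ be their union, with its given partition. Let $W_{j+1}$ consist of $W_j$ and all neighbours of its tiles. These sets are clopen and exhaust the compact space of tiles, so some $W_j$ is everything. Inductively partition $W_{j+1}-W_j$ into finitely many intervals, each crossing an edge into a block of $W_j$. The packet is a union of leaves, so every new block leads to a trap. ∎

For the rest of this section, $X$ is full and coorientable. A minimal set $\mu$ of $\hat X$ is *trapped* if every neighbourhood of $\mu$ contains a trap that meets $\mu$. It is *infinite* if it has infinitely many tiles. In that case it contains no compact leaf, has no isolated points, and is disjoint from $X$.

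**Lemma 5.** *If $\mu$ is not trapped, then its leaves have trivial holonomy germs in $\hat X$.*

*Proof.* Otherwise some simple cycle in the dual graph of a leaf has a nontrivial germ $g$ at a tile $x\in\mu$. This tile is a limit from exactly one side, say from above. There are tiles $y\in X$ arbitrarily close to $x$ with $gy\ne y$. Reversing the cycle if necessary, assume $gy<y$. The images of $[x,y]$ along the cycle form an arbitrarily thin trap. ∎

**Lemma 6.** *The compact leaves of $\hat X$ have at most $2n$ different areas. There is a packet of intervals outside which lie only finitely many minimal sets, each infinite or trapped.*

*Proof.* Take any family of minimal sets with closed union. Call a member *outer* if it contains the first or last tile of this union over some triangle. There are at most $2n$ outer members. Let $Z$ be their union, and let $\mu$ be a member that is not outer.

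Each tile of $\mu$ lies in an open gap $(a,b)$ between consecutive tiles of $Z$. For neighbouring tiles across $e$, both gaps equal the gap of $Z$ in $\hat X_e$ containing their common edge. So each of these gaps crosses every edge onto another. By compactness, $\mu$ meets finitely many of them. Their ends therefore lie on compact outer leaves. The first and last tiles of $\mu$ in these gaps form a finite set closed under taking neighbours, so $\mu$ is a compact leaf too.

Coorient $\mu$, and send each tile to the end of its gap on the positive side. This is a covering of an outer leaf $\mu'$. As $\mu'$ is coorientable, it is approached from one side only. The fibres of the covering are thus finite ordered sets, which monodromy cannot permute. So $\mu$ and $\mu'$ have equal area.

Applied to finite families, this shows that there are at most $2n$ areas and at most $2n$ infinite minimal sets. A limit of leaves of bounded area is compact, so the union of all minimal sets is closed.

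Now apply the argument to the family of all minimal sets. Those that are not outer lie in finitely many gaps, because the ends of these gaps lie on compact outer leaves. No point of $\hat X$ is a limit from both sides, so the closures of these gaps are disjoint intervals. They form a packet. Add to it, tile by tile, the finitely many compact leaves of $X$ not yet included.

Only outer minimal sets remain. A compact one consists of non-isolated tiles. If it were not trapped, Lemma 5 and Reeb stability would give infinitely many compact leaves near it, outside the packet. This is impossible. ∎

Every leaf has a minimal set in its closure. Choosing traps in disjoint neighbourhoods of the minimal sets outside the packet, we conclude from Lemmas 4 and 6:

$(**)$ *If every infinite minimal set of $\hat X$ is trapped, then $\hat X$ has a drain.*

## 5. A closing lemma

**Proposition 7.** *Let $X$ be countable, full and coorientable. Suppose that $\hat X$ has an infinite minimal set $\mu$ that is not trapped. Then there is a countable, full, coorientable ordered surface whose compact leaves have more distinct areas than those of $X$.*

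*Proof.* Choose one compact leaf of $X$ of each area that occurs, and let $A$ be an upper bound for these areas. Choose a clopen neighbourhood $W$ of $\mu$ that misses the chosen leaves and contains no trap meeting $\mu$. A *$\mu$-interval* is a nonempty clopen convex subset of $\mu_f$, for some triangle $f$.

**Step 1: boxes.** Partition the tiles of $\mu$ into finitely many $\mu$-intervals, called *boxes*. Call a nonempty family of boxes *closed* if, for each member and each of its three edges, some tile of that member has its neighbour in a member. Take the partition so fine that:

* the convex hull in $\hat X$ of every box lies in $W$;
* every closed family has more than $A$ members.

The second condition can be met. Otherwise, pick a tile in each member of a small closed family, and pass to a convergent subnet as the partition is refined. The limit is a finite subset of $\mu$ closed under taking neighbours, which is impossible.

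For an edge or vertex $\tau$, divide $\mu_\tau$ into boxes by the common refinement of the boxes of the incident triangles. Each such box lies in one sheet. Whenever $\tau$ is a face of $\sigma$, a box $J$ of $\sigma$ is a sum of boxes of $\tau$:
$$J=J_1+\dots+J_r. \tag{1}$$

**Step 2: weights.** *There are positive integers $w(J)$ such that $w(J)=\sum w(J_i)$ in every instance of (1).*

A *copy* of a $\mu$-interval $K$ is its image after crossing a sequence of edges. No copy of $K$ is a proper subset of $K$. Otherwise the square of the resulting map $K\to K$ would be increasing and would move an end of $K$. The orbit of that end would converge to a fixed point with nontrivial germ, contradicting Lemma 5.

Let $N_K(J)$ be the largest number of disjoint copies of $K$ in a $\mu$-interval $J$, and put $N_K=\sum_fN_K(\mu_f)$. By minimality and compactness, for each $J$ we can partition $\mu$ into some finite number $q(J)$ of $\mu$-intervals, each having a copy properly contained in $J$.

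For $J=K$, no copy of $K$ fits inside one of these pieces. Each copy therefore straddles a division point, and $N_K\le q(K)<\infty$. For general $J$, counting copies inside pieces and copies straddling division points gives
$$N_K\le q(J)\,\bigl(N_K(J)+1\bigr). \tag{2}$$

A box of an edge or vertex is a $\mu$-interval in each triangle around it in its sheet, and these are copies of one another. So $N_K$ is well defined on all boxes. In (1) it satisfies
$$0\le N_K(J)-\sum_i N_K(J_i)\le r-1. \tag{3}$$

The leaves of $\mu$ have infinitely many tiles, so small $\mu$-intervals $K$ make $N_K$ arbitrarily large. Take a sequence with $N_K\to\infty$ along which $N_K(J)/N_K$ converges for every box $J$. The limits are positive by (2) and additive by (3). A finite homogeneous integer linear system with a positive real solution has a positive integer solution. This proves the claim.

**Step 3: holonomy in the gaps.** A *small gap* is a set $[a,b]\subset\hat X_f$, where $a<b$ are consecutive tiles of $\mu$ in the same box. Small gaps are pairwise disjoint and lie in $W$. Form a graph $\Gamma$ whose vertices are the small gaps, joining two when one crosses an edge onto the other.

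*The loops of $\Gamma$ based at a small gap act on it either trivially or through a single decreasing involution.*

An *end segment* of $[a,b]$ is a set $[a,x]$ or $[x,b]$ with $x\in X\cap[a,b]$. There is no cycle $H_0\to\dots\to H_0$ of pairwise disjoint end segments that follows edges of $\Gamma$ and has a strict arrow. Indeed, their ends in $\mu$ would trace a loop with trivial holonomy germ. We could then extend each $H_i$ slightly beyond its end in $\mu$, consistently around the cycle. This would give a trap in $W$ meeting $\mu$.

Choose a spanning tree in a component of $\Gamma$, and use it to identify all gaps of that component with one gap $G$. Each remaining directed edge gives a monotone bijection of $G$.

If such a bijection is increasing and nontrivial, it moves a point of $X$. Then it or its inverse maps an end segment properly into itself. Its simple cycle in $\Gamma$ gives a forbidden cycle.

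Next suppose that two such bijections $s,t$ are decreasing and different, say $sx\ne tx$ with $x\in X$. By coorientability, $tx\ne x$. Let $H$ be the end segment from $x$ that does not contain $tx$, and put $H'=tH$. Then $H$ and $H'$ are disjoint, and either $sH\subsetneq H'$ or $s^{-1}H'\subsetneq H$. So we can pass from $H$ to $H'$ and back, with a strict arrow, using $s,t^{-1}$ in the first case and $t,s^{-1}$ in the second. Connect these two crossings by simple paths in the tree, carrying $H$ along one and $H'$ along the other. This again gives a forbidden cycle.

Thus the increasing generators are trivial. The decreasing generators, including their inverses, are all equal. This proves the claim.

**Step 4: surgery.** Add to $X$ the finitely many leaves of $\mu$ through the ends of the boxes. Thicken every leaf by a product bundle with fibre $\mathbb Q$, and call the result $Y$. The *content* of a small gap is the part of $Y$ over it. If nonempty, it is a countable dense order without endpoints. The involutions of Step 3 have no fixed points, by coorientability.

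Let $D=\mathbb Q-\{0\}$, with a change of coorientation acting by $x\mapsto-x$. By Step 3, we can identify every nonempty content with $D$, compatibly with all edges of $\Gamma$.

For each box $J$ of each simplex, put
$$R(J)=1+D+1+\dots+D+1,$$
with $w(J)$ one-point summands. Define $X'_\tau$ from $Y_\tau$ by replacing, for every box $J$ of $\tau$, everything strictly between the two thickened ends of $J$ by $R(J)$.

Let $\tau$ be a face of $\sigma$. Outside the replaced parts, keep the old inclusion. For a box $J$ as in (1), let $G_i$ be the content of the gap between $J_i$ and $J_{i+1}$. It is nonempty, since it contains the thickened ends of these boxes. Between the ends of $J$, the set $X'_\tau$ is
$$R(J_1)+G_1+R(J_2)+\dots+G_{r-1}+R(J_r).$$
Step 2 and the identifications $G_i\cong D$ identify this with $R(J)$. If $\sigma$ is an edge, the two triangles beside it give the same identification of $G_i$, because the corresponding gaps are joined in $\Gamma$.

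These inclusions $X'_\sigma\subset X'_\tau$ commute. Indeed, along both routes from a triangle to a vertex, each gap is identified with $D$ by the map belonging to that triangle. Condition $(*)$ holds because each vertex box lies in one sheet. So $X'$ is a countable full ordered surface.

The chosen compact leaves miss $W$, so copies of them survive in $X'$. The one-point summands form a nonempty finite set of tiles closed under taking neighbours, and so form compact leaves. The boxes used by any one of these leaves form a closed family, so its area exceeds $A$.

Finally, double $X'$. This preserves the areas of coorientable leaves and decreases no area. ∎

## 6. Proofs of Theorems A, B and D

**Proof of Theorem A.** A splitting without sinks fully carries a lamination by Theorem C, and then so does $B$.

Conversely, suppose that $B$ fully carries a lamination. Take finitely many leaves that together pass over every triangle, and double them. This gives a countable, full, coorientable ordered surface. By Lemma 6, we can choose such a surface $X$ whose compact leaves have the greatest possible number of distinct areas. By Proposition 7, every infinite minimal set of $\hat X$ is trapped. By $(**)$ and Lemma 3, $B$ has a splitting without sinks. ∎

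**Proof of Theorem B.** A branched surface with boundary fully carries a lamination if and only if its double along the boundary does. So assume that $B$ has no boundary, and run two procedures in parallel.

The first enumerates the splittings of $B$. They are specified by compact piecewise linear surfaces in $N(B)$; compare the proof of [AL, Theorem 2.8]. It stops on finding a splitting without sinks. By Theorem A, it stops exactly when $B$ fully carries a lamination.

The second stops exactly when $B$ does not. Such a procedure is given in [AL, Theorem 3.6], where it is noted that Oertel already knew the result. Here is an alternative. By Section 2, a full ordered surface is a model of a first-order sentence that can be read off the triangulation. The sentence has one nonempty ordered sort for each simplex, commuting inclusions, and condition $(*)$. Search for a proof of its negation. By Lemma 1 and Gödel's completeness theorem, one exists exactly when $B$ fully carries no lamination. ∎

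**Proof of Theorem D.** Let $X$ be the ordered surface obtained by doubling $\lambda$. The fibres of $\lambda$ are compact, so the projection extends to a continuous monotone map $\hat X\to\lambda$. This map is at most four-to-one and is a covering on each leaf. Take the packet of Lemma 6. Choose disjoint neighbourhoods, missing the packet, of the minimal sets outside it, and choose traps there for those that are trapped.

Any remaining minimal set $\mu$ is infinite and has trivial holonomy germs. Its image in $\lambda$ contains a leaf that is not a plane. Hence $\mu$ contains a noncompact leaf $\Lambda$ whose fundamental group is free and nontrivial. Choose a homomorphism $\pi_1\Lambda\to\mathbb Z$ that is negative on some directed simple cycle of the dual graph.

Coorient $\Lambda$ so that it is a limit from below. Thicken it with fibre $\mathbb Z\cup\{\pm\infty\}$, with monodromy the corresponding translations. The fibres remain compact and totally disconnected.

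At a tile of the cycle, take the interval running from a tile of $X$ just below $\Lambda$ up to $0\in\mathbb Z$. Going round the cycle fixes its lower end and lowers its upper end. So its images form a thin trap. This trap contains the preimage of an open set meeting $\mu$. It therefore meets every leaf whose image in $\hat X$ has $\mu$ in its closure.

After doing this for each remaining $\mu$, Lemma 4 gives a drain of intervals. Each cut between blocks either projects to a gap of $\lambda$, or lies inside the preimage of one tile of $\lambda$. Collapse the preimage of every tile to a point, except over the finitely many leaves containing tiles of the latter kind. No cut between blocks is collapsed, nor is its image across an edge. So the drain descends, with closed blocks.

The new fibres are obtained from those of $\lambda$ by replacing countably many points with countable compact ordered sets, so they embed in $\mathbb R$. By Lemma 1(a), we have a lamination obtained from $\lambda$ by replacing finitely many leaves with laminated $I$-bundles. Lemma 3 finishes the proof. ∎
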